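\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Rf}{\mathcal R}
\newcommand{\HH}{\mathcal H}
\newcommand{\U}{\mathcal U}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\stm}[2]{\par\medskip\noindent{\bf #1} {\it #2}\par\medskip}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\epf}{\ $\square$\par\medskip}

\title[Central coordinates and integrable billiards]
{Central Coordinates and the Rigidity\\ of Integrable Billiards\\
on Symmetric Symplectic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a plane oval whose outer billiard is integrable from the
boundary up to an invariant curve of triangles is an ellipse, assuming
neither symmetry nor closeness to an ellipse. For centrally symmetric
tables we show that integrability up to an invariant curve of
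quadrilaterals is enough, for outer billiards on the euclidean plane, the
sphere and the hyperbolic plane, and for ordinary billiards on the last
two. This extends the theorem of Bialy and Mironov to these five billiards.
All cases follow from one integral inequality, written in the centers and
chords of the billiard map, which takes the same form in every geometry.
\end{abstract}

\maketitle

\section{Introduction}

The billiard inside an ellipse is integrable, and a conjecture going back
to Birkhoff and Poritsky says that no other convex table shares this
property. Conics are also integrable on the sphere and on the hyperbolic
plane. The same is true for the outer billiard, which moves a point outside
an oval by reflecting it in the point of contact of a tangent line
\cite{T1}\cite{T2}. In each of these settings one asks whether a table must
be a conic as soon as a region of its phase space is filled with invariant
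curves.

Positive answers are known for euclidean billiards close to ellipses
\cite{ADK}\cite{KS}, and when there is a polynomial integral
\cite{G}\cite{GS}. For arbitrary tables, Bialy introduced a method modelled
on Hopf's rigidity theorem. It shows that a billiard whose {\it whole} phase
space is foliated by invariant curves is circular, in the plane \cite{B1}
and in constant curvature \cite{B2}, and that an outer billiard in the
euclidean plane with this property is elliptic \cite{B3}. Bialy and Mironov
\cite{BM} then proved that a centrally symmetric euclidean billiard is
elliptic if the foliation merely extends from the boundary to an invariant
curve of $4$-periodic orbits. That theorem has been carried over to
symplectic billiards \cite{BBN}. To our knowledge it has remained open
whether it holds for outer billiards and on curved surfaces, and whether a
theorem of this kind holds for outer billiards without the symmetry.

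Here we answer these questions. For the outer billiard in the euclidean
plane we need no symmetry, provided the invariant curves reach rotation
number $1/3$ (Theorem 5.1). This contains the theorem of \cite{B3}, where
they must fill the whole exterior of the table, up to the limiting rotation
number $1/2$. For centrally symmetric tables, rotation number $1/4$ is
enough, for the outer billiards on $\R^2$, $S^2$, $H^2$ and for the ordinary
billiards on $S^2$, $H^2$ (Theorem 6.1).

Our starting point is the work of Rios and Ozorio de Almeida \cite{RO}. They
describe a canonical transformation of a symmetric symplectic space by the
center and the chord of each pair formed by a point and its image. Two
transformations then compose through the stationary area of a triangle with
given midpoints (see also \cite{W}). On $S^2$ and $H^2$ this area satisfies
\[
\sin\tfrac12\Delta(m_0,m_1,m_2)=\det(m_0,m_1,m_2).
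\]
A billiard map is a transformation whose centers lie on a curve and whose
chords are tangent to it, as is familiar in flat space \cite{T1}\cite{ACT}.
Now, if $m_0$ is the center of the table, the determinant above only sees
the projections of $m_1$ and $m_2$ along $m_0$. This suggests projecting all
centers and chords to the plane in the same way. The table becomes a curve
$\gamma$ in $\C$, with $\gamma''=-k\gamma$, and the ends of a chord become
$(\gamma\pm s\gamma')/N$. We show that the functional
\[
\HH(\alpha)=\oint_\alpha 2\sqrt k\,\arctan(s\sqrt k)\,dt
+\re\oint_\alpha\log\frac{\gamma+s\gamma'}{\gamma-s\gamma'}\;d\log(N\gamma')
\]
of an invariant curve $\alpha$ cannot decrease across an integrable region,
whatever the geometry. When $\alpha$ consists of periodic orbits, the
relations among their midpoints bound $\HH(\alpha)$ in the opposite
direction.

Several ingredients are due to others. Integrating a Riccati inequality over
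phase space is the method of \cite{B1}. The use of polar coordinates and of
the Blaschke--Santal\'o inequality for outer billiards comes from \cite{B3}.
Stopping at a periodic curve, and exploiting the symmetry of its
quadrilaterals, comes from \cite{BM}. What we add is the closed form of
$\HH$ for an arbitrary invariant curve, common to all the geometries, its
exact value for quadrilaterals, and a sharp estimate for triangles.

We describe the five billiards together in \S2 and compute in central
coordinates in \S3. The inequality for $\HH$ is proved in \S4. It is applied
to triangles in \S5 and to quadrilaterals in \S6. Two computations needed in
\S5 are carried out in the Appendix.

\section{Billiards as Point Reflections}

We write points of $\R^3=\C\times\R$ as $X=(\hat X,X_3)$, and put
$O=(0,1)$ and $[z,w]=\operatorname{Im}(\bar zw)$. Let $(\kappa,\epsilon)$ be
one of the pairs $(0,1)$, $(1,1)$, $(-1,1)$, $(1,-1)$, and let
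\[
\langle X,X\rangle=\kappa|\hat X|^2+\epsilon X_3^2,\qquad
M=\{X:\langle X,X\rangle=1\}.
\]
If $\kappa\le0$ we keep only the component $X_3>0$. The surface $M$ carries
the area form $\omega_X=\det(X,\cdot,\cdot)$ and the point reflections
$\Rf_m(X)=2\langle X,m\rangle m-X$, $m\in M$. In all four cases we also put
$\Rf_O(X)=(-\hat X,X_3)$.

\stm{Definition 2.1}{A {\bf table} is a closed $C^2$ curve $m=(\gamma,q)$ in
$M$, with $q>0$, such that $\gamma/q$ is a simple curve of positive
curvature running counterclockwise around $0$. It is {\bf symmetric} if it
is invariant under $\Rf_O$. It is a {\bf conic} if $\gamma/q$ is an
ellipse.}

We parametrize a table by $t\in\R/L\mathbb Z$ so that $[\gamma,\gamma']=1$.
Then
\begin{equation}\label{frame}
\gamma''=-k\gamma,\qquad m''=-km+DO,\qquad D=\det(m,m',m'')>0,
\end{equation}
with $k$ and $D$ continuous. Put $g=\langle m',m'\rangle$. From
$\langle m,m'\rangle=0$ and \eqref{frame},
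\begin{equation}\label{g}
g=k-\epsilon Dq,\qquad g'=2\epsilon Dq'.
\end{equation}

For each $t$ let $C(r),S(r)$ solve $\partial_rC=-gS$, $\partial_rS=C$, with
$C(0)=1$ and $S(0)=0$. Thus $C^2+gS^2=1$. The chords with center $m(t)$
which are tangent to the table have ends
\begin{equation}\label{chord}
X_\pm(t,r)=Cm\pm Sm',\qquad X_+=\Rf_m(X_-).
\end{equation}
Here $r>0$ if $\kappa\le0$. If $\kappa=1$ we take $0<r<\pi/\sqrt g$, and we
require $g>0$, which holds in the examples below. The {\it billiard map} is
$T:X_-\mapsto X_+$.

\medskip
\noindent{\it Examples:} The pairs $(0,1)$, $(1,1)$ and $(-1,1)$ give the
outer billiards on $\R^2$, $S^2$ and $H^2$. For the ordinary billiard in a
convex domain of $S^2$ or $H^2$, represent an oriented geodesic by its unit
normal vector. These vectors form $M$, for the pairs $(1,1)$ and $(1,-1)$
respectively. Suppose that the domain contains $O$ and has a $C^2$ boundary
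of positive curvature. The geodesics tangent to the boundary then form a
table $m$, the dual curve, and $m'$ is parallel to the tangent vector of the
boundary, so $g>0$. A ray which hits the boundary at an angle $\delta$, and
its reflection, are $\cos\delta\;m\mp\sin\delta\;m'/\sqrt g$. This is
\eqref{chord}. The dual curve is symmetric, or a conic, exactly when the
boundary is.

\medskip
We use the following standard facts \cite{T1}\cite{T2}\cite{B2}. Both maps
$(t,r)\mapsto X_\pm$ are $C^1$ diffeomorphisms onto the same open annulus in
$M$, the phase space. We give the point $X_-(t,r)$ the coordinates $(t,r)$
and write $(t_n,r_n)$ for its $n$-th image. Then $T$ preserves orientation
and is a twist map, $\partial t_1/\partial r>0$. It tends to the identity as
$r\to0$, and we lift it to $t\in\R$ accordingly.

\stm{Definition 2.2}{An {\bf invariant circle} is a $T$-invariant simple
closed curve going once around the phase space. Its {\bf inside} is the open
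region between it and the end $r=0$. A region is {\bf integrable} if each of
its points lies on an invariant circle.}

A region foliated by invariant circles is integrable, but we ask for no
regularity of the family. By Birkhoff's theorem \cite[Ch.~I]{H}, an
invariant circle $\alpha$ of an area preserving $C^1$ twist map is the graph
of a Lipschitz function $r(t)$. Hence $T$ acts on $\alpha$ by an increasing
bi-Lipschitz map $t\mapsto\tau(t)$. We call $\alpha$ a {\it $p$-periodic
circle} if $\tau^p(t)=t+L$ for all $t$.

\stm{Lemma 2.1}{Let $X_n=T^nX_0$ be an orbit on an invariant circle. There
are tangent vectors $\xi_n=dT^n\xi_0$ such that $dt(\xi_n)>0$ and
$[\hat X_n,\hat\xi_n]>0$ for all $n\in\mathbb Z$.}

\pf Parametrize the circle by $t$, and let $\xi_0$ be a limit of difference
quotients at $X_0$. Each $\tau^n$ is increasing and bi-Lipschitz, so
$dt(\xi_n)>0$ for all $n$.

At $X_n$ consider $e_{\rm out}=-\partial_rX_-$, tangent to the outgoing
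chord, and $e_{\rm in}=\partial_rX_+$, tangent to the incoming chord. Let
$dt_-=d(t\circ T^{-1})$. Then $dt(e_{\rm out})=dt_-(e_{\rm in})=0$. The
twist of $T$ gives $dt(e_{\rm in})>0$, and the opposite twist of $T^{-1}$
gives $dt_-(e_{\rm out})>0$. Both $dt$ and $dt_-$ are positive on $\xi_n$,
so $\xi_n$ is a positive combination of $e_{\rm out}$ and $e_{\rm in}$.
Finally, \eqref{chord} and $C^2+gS^2=1$ give
$[\hat X_n,\hat e_{\rm out}]=[\hat X_n,\hat e_{\rm in}]=1$. \epf

Periodic circles are present in every integrable region that is wide enough:

\stm{Lemma 2.2}{If an invariant circle has rotation number greater than
$1/p$ and its inside $\U$ is integrable, then $\U$ contains a $p$-periodic
circle.}

\pf Take $X_0\in\U$, the vectors $\xi_n$ of Lemma 2.1, and
$\chi_n=dT^n(\partial_r)$. We have
\[
dt(\xi_n)\,dt(\chi_{n+1})-dt(\chi_n)\,dt(\xi_{n+1})
=\frac{\partial t_1}{\partial r}(X_n)\;(dt\wedge dr)(\xi_n,\chi_n)>0.
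\]
So $dt(\chi_n)/dt(\xi_n)$ increases strictly from $0$, and
$\partial t_p/\partial r>0$ in $\U$. Now $t_p-t<L$ for small $r$, while
$t_p-t>L$ on the given circle. Therefore the equation $t_p=t+L$ defines a
continuous graph in $\U$. A point of this graph and its $p$-th image lie on
one invariant circle, over the same $t$, so they coincide. The graph is thus
the set of points of $\U$ which close up after $p$ steps and one turn, and
this set is invariant. \epf

\section{Central Coordinates}

On the part of phase space where $C>0$, we describe a chord by the parameter
$t$ of its center and by $s=S/C$. If $C>0$ on an invariant circle, then
$C>0$ on its inside as well. With $N=1/C=\sqrt{1+gs^2}$,
\[
X_\pm=\frac{m\pm sm'}{N},\qquad \hat X_\pm=\frac{x_\pm}{N},\qquad
x_\pm=\gamma\pm s\gamma'.
\]
By \eqref{frame}, the pull-backs of $\omega$ by $X_+$ and by $X_-$ are both
equal to $\varrho\,ds\wedge dt$, where $\varrho=sD/N^3$. This is the
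invariant measure of $T$.

Since $[x_-,x_+]=2s>0$, the ratio $x_+/x_-$ lies in the upper half-plane.
We denote its principal logarithm by $\ell$. It extends in a $C^1$ way to
$s=0$, where it vanishes. Note also that
\begin{equation}\label{Ng}
N\gamma'=(\hat X_+-\hat X_-)\big/[\hat X_-,\hat X_+].
\end{equation}
We shall use the abbreviations
\begin{gather*}
a=1+s^2k,\qquad \theta_\pm=a\,dt\pm ds,\qquad b_\pm=\re(\gamma'/x_\pm),\\
\nu=d\log N=\nu_s\,ds+\nu_t\,dt,\qquad \lambda_\pm=\mp sk\,dt-\nu,\\
j_\pm=\epsilon N^2(X_\pm)_3\,\varrho,\qquad j=\tfrac12(j_++j_-).
\end{gather*}

\stm{Lemma 3.1}{The following identities hold:
\begin{gather}
[\hat X_\pm,d\hat X_\pm]=\theta_\pm/N^2,\qquad
d\log|\hat X_\pm|=b_\pm\theta_\pm+\lambda_\pm,\label{polar}\\
\lambda_\pm=\mp(\nu_s\theta_\pm+j_\pm\,dt),\qquad j=sk-a\nu_s.\label{lam}
\end{gather}}

\pf From $\gamma''=-k\gamma$ we get
$dx_\pm=\gamma'\theta_\pm\mp sk\,x_\pm\,dt$. Since $[x_\pm,\gamma']=1$, this
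gives \eqref{polar}. By \eqref{g},
\[
\nu_s=\frac{sg}{N^2},\qquad \nu_t=\frac{\epsilon s^2Dq'}{N^2},\qquad
sk-a\nu_s=\frac{s(k-g)}{N^2}=\frac{\epsilon sDq}{N^2}.
\]
Hence $sk-a\nu_s\pm\nu_t=\epsilon sD(q\pm sq')/N^2=j_\pm$, which gives
\eqref{lam}. \epf

The next identity is the reason why all the geometries can be treated at
once. Its left side will be the integrand of our inequality. On its right
side the metric enters only through $N$, and only in an exact form.

\stm{Lemma 3.2}{Suppose $k>0$, and let $G=j_-b_--j_+b_++2j\nu_s+2j^2/a$.
Then
\begin{equation}\label{G}
G\,ds\wedge dt=-\frac{2k}{1+s^2k}\,ds\wedge dt
-\re\big\{d\ell\wedge d\log(N\gamma')\big\}.
\end{equation}}

\pf By \eqref{lam}, $\lambda_\pm\wedge\theta_\pm=j_\pm\,ds\wedge dt$. So
\eqref{polar} gives
$j_\pm b_\pm\,ds\wedge dt=\lambda_\pm\wedge(d\log|x_\pm|-\nu)$, and
\[
(j_-b_--j_+b_+)\,ds\wedge dt
=sk\,dt\wedge d\log|x_-x_+|-d(\re\ell)\wedge\nu+2sk\nu_s\,ds\wedge dt.
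\]
By \eqref{lam} again, $2j\nu_s+2j^2/a=2skj/a=2s^2k^2/a-2sk\nu_s$. Next,
using $\mp s\gamma'/x_\pm=\gamma/x_\pm-1$,
\begin{align*}
sk\,dt\wedge d\log(x_-x_+)
&=k\Big(\frac\gamma{x_-}+\frac\gamma{x_+}-2\Big)ds\wedge dt\\
&=-d\ell\wedge d\log\gamma'-2k\,ds\wedge dt .
\end{align*}
We take the real part of the last formula and combine the three. Since
$2s^2k^2/a-2k=-2k/a$, the result is \eqref{G}. \epf

\section{The Central Inequality}

\stm{Definition 4.1}{Suppose $k>0$. For an invariant circle $\alpha$ on
which $C>0$, traversed with increasing $t$, we set
\begin{equation}\label{H}
\HH(\alpha)=\oint_\alpha 2\sqrt k\,\arctan(s\sqrt k)\,dt
+\re\oint_\alpha\ell\,d\log(N\gamma').
\end{equation}}

\stm{Proposition 4.1}{Suppose $k>0$, and let $\alpha$ be an invariant circle
on which $C>0$. If the inside of $\alpha$ is integrable, then
$\HH(\alpha)\ge0$. Likewise, if $\alpha_0$ is an invariant circle inside
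$\alpha$ and the region between them is integrable, then
$\HH(\alpha)\ge\HH(\alpha_0)$.}

\pf Let $\U$ be the region in question. It is invariant, and its closure in
the coordinates $(t,s)$ is compact. For a tangent vector $\xi$ at $X$ with
$[\hat X,\hat\xi]>0$, consider the weighted slope
\[
W(X,\xi)=\epsilon X_3\;\frac{d\log|\hat X|(\xi)}{[\hat X,\hat\xi]}.
\]
Take an orbit in $\U$, with the vectors of Lemma 2.1, and put
$W_n=W(X_n,\xi_n)$.

The vectors $\xi_n$ and $\xi_{n+1}$ describe one variation of the chord from
$X_n$ to $X_{n+1}$. Let $A_\pm$ be the values of $\theta_\pm$ on this
variation, divided by the value of $dt$. Then $A_++A_-=2a$. By
\eqref{polar} and Lemma 2.1, both $A_\pm$ are positive. Lemma 3.1 gives
\begin{equation}\label{W}
\varrho W_n=j_-(b_-+\nu_s)+\frac{j_-^2}{A_-},\qquad
\varrho W_{n+1}=j_+(b_+-\nu_s)-\frac{j_+^2}{A_+},
\end{equation}
with all coefficients evaluated at that chord.

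The functions $j_\pm/\varrho$, $b_\pm$ and $\nu_s$ are bounded on $\U$. So
the first formula in \eqref{W} bounds every $W_n$ from below, and the second
bounds every $W_n$ from above. Thus $|W_n|\le B$, where $B$ depends only on
$\U$. By the Cauchy--Schwarz inequality,
$j_-^2/A_-+j_+^2/A_+\ge(j_-+j_+)^2/(2a)=2j^2/a$. Subtracting the two formulas
in \eqref{W}, we get $W_n-W_{n+1}\ge(G/\varrho)(X_n)$. Therefore
\[
\sum_{n=0}^{p-1}(G/\varrho)(T^nX)\le2B
\qquad\text{for all $X\in\U$ and $p\ge1$.}
\]
This inequality no longer involves the vectors $\xi_n$, and $G/\varrho$ is
bounded and continuous on $\U$. We integrate against the finite invariant
measure $\varrho\,ds\,dt$, divide by $p$ and let $p\to\infty$. The result is
$\int_\U G\,ds\,dt\le0$.

The functions $\ell$ and $N\gamma'\ne0$ are $C^1$, and the boundary of $\U$
is Lipschitz, so Stokes' theorem applies to \eqref{G}. Moreover,
$\int_0^s2k\,du/(1+u^2k)=2\sqrt k\arctan(s\sqrt k)$. It follows that
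$\int_\U G\,ds\,dt=\HH(\alpha_0)-\HH(\alpha)$. The first term is absent when
the inner boundary is $s=0$. \epf

\noindent{\it Example:} For a round table centered at $O$, the angle
$\varphi=\arctan(s\sqrt k)$ is constant on the circles $s={\rm const}$, and
$\ell=2i\varphi$. The two terms of \eqref{H} are $\pm4\pi\varphi$, so the
inequality is sharp.

\medskip
We shall compare $\HH$ with an affine invariant of $\gamma$. If $k>0$, then
$[\gamma',\gamma'']=k$ shows that $\gamma$ bounds a convex body $K$. The
curve $\gamma'$ bounds the polar body $K^\circ$, turned by a right angle.
Their areas are given by
\begin{equation}\label{areas}
\oint dt=2|K|,\qquad \oint k\,dt=2|K^\circ|.
\end{equation}
The {\it Blaschke--Santal\'o inequality} (see \cite{MP}) says that
\begin{equation}\label{BS}
|K|\,|K^\circ|\le\pi^2
\end{equation}
when the origin is the Santal\'o point of $K$, with equality only for
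ellipses. This point is interior to $K$, and it is the center of $K$ if $K$
is centrally symmetric.

\section{Circles of Triangles}

In this section $T$ is the outer billiard about a convex body $K$ in the
euclidean plane, whose boundary is $C^2$ with positive curvature. Here
$C=N=1$ and $k>0$, and the origin may be any interior point of $K$.

\stm{Proposition 5.1}{Every $3$-periodic circle $\alpha$ satisfies
\[
\HH(\alpha)\le\frac{4\pi}3\Big(\sqrt{|K|\,|K^\circ|}-\pi\Big).
\]}

\pf Indices are taken modulo $3$. Let $z_1,z_2,z_3$ be the orbit on $\alpha$
whose midpoints are $\gamma_i=\gamma(t_i)=(z_i+z_{i+1})/2$, where now
$t_1=t$, $t_2=\tau(t)$ and $t_3=\tau^2(t)$. All of these are Lipschitz
functions of $t$, and a dot denotes $d/dt$. The sides are
$e_i=z_{i+1}-z_i=2s_i\gamma'(t_i)$, and $s_i=[z_i,z_{i+1}]/2$ is the area of
the triangle $0z_iz_{i+1}$. Each midpoint moves along its own side:
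\[
\dot\gamma_i=v_ie_i,\qquad v_i=\dot t_i/(2s_i)>0.
\]
So the area $s_1+s_2+s_3$ of the triangle with these midpoints has derivative
$\sum[\dot\gamma_i,e_i]=0$. Both sides of the proposition are unchanged by
dilations, and we normalize this area to be $1$. Then $[e_i,e_{i+1}]=2$.

The midpoints determine the sides, by $e_3=2(\gamma_1-\gamma_2)$ and
cyclically. Hence $\dot e_3=2(v_1e_1-v_2e_2)$ and
$[e_3,\dot e_3]=4(v_1+v_2)$. On the other hand,
$[e_3,\dot e_3]=4s_3^2\,k(t_3)\dot t_3$. Thus
\begin{equation}\label{PQ}
P_i:=\dot t_i=2s_iv_i,\qquad
Q_i:=k(t_i)\,\dot t_i=(v_{i-1}+v_{i+1})/s_i^2 .
\end{equation}
Also $s_3=[\gamma_3,e_3]/2$, so $\dot s_3=[\gamma_3,v_1e_1-v_2e_2]$. Since
$\gamma_3=\gamma_1+e_2/2=\gamma_2-e_1/2$, we have
$[\gamma_3,e_1]=2s_1-1$ and $[\gamma_3,e_2]=2s_2-1$. Therefore
\begin{equation}\label{sdot}
\dot s_i=(1-2s_{i-1})\,v_{i-1}-(1-2s_{i+1})\,v_{i+1}.
\end{equation}
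Put $P=\sum P_i$, $Q=\sum Q_i$ and
\begin{equation}\label{eta}
\eta=\frac12\sum_i\frac{\dot s_i}{s_i}\,\log\frac{s_{i-1}}{s_{i+1}} .
\end{equation}
In the Appendix we prove the identity
\begin{equation}\label{A1}
3\oint_\alpha\ell\,d\log\gamma'=-4\pi^2+\int_0^L\eta\,dt
\end{equation}
and the pointwise estimate
\begin{equation}\label{A2}
\frac12\sum_is_iQ_i+\eta\le\frac{\sqrt3}2\sqrt{PQ}.
\end{equation}

Each $t_i$ runs once around the table, so \eqref{A1} gives
\[
3\HH(\alpha)=\int_0^L\Big\{\sum_i2\sqrt{P_iQ_i}\,
\arctan\big(s_i\sqrt{Q_i/P_i}\,\big)+\eta\Big\}dt-4\pi^2 .
\]
By concavity, $\arctan u\le\pi/3+(u-\sqrt3)/4$ for $u\ge0$. The integrand is
therefore at most
\[
\Big(\frac{2\pi}3-\frac{\sqrt3}2\Big)\sum_i\sqrt{P_iQ_i}
+\frac12\sum_is_iQ_i+\eta\ \le\ \frac{2\pi}3\sqrt{PQ},
\]
where we used $\sum\sqrt{P_iQ_i}\le\sqrt{PQ}$ and \eqref{A2}. Finally, by the
Cauchy--Schwarz inequality and \eqref{areas},
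$\int_0^L\sqrt{PQ}\,dt\le6\sqrt{|K|\,|K^\circ|}$. \epf

\stm{Theorem 5.1}{Let $K$ be a plane convex body with $C^2$ boundary of
positive curvature. If its outer billiard has a $3$-periodic circle whose
inside is integrable, then $K$ is an ellipse.}

\pf Put the origin at the Santal\'o point. Propositions 4.1 and 5.1 give
$|K|\,|K^\circ|\ge\pi^2$, so equality holds in \eqref{BS}. \epf

By Lemma 2.2 there is also a version which does not mention periodic orbits:

\stm{Corollary 5.1}{If the outer billiard about $K$ is integrable inside some
invariant circle of rotation number greater than $1/3$, then $K$ is an
ellipse.}

The existence of a $3$-periodic circle is not enough by itself, for there
are many other tables with such a circle \cite{GT}.

\section{Circles of Quadrilaterals}

We return to an arbitrary pair $(\kappa,\epsilon)$ and let the table be
symmetric, so that $m(t+L/2)=\Rf_Om(t)$. In the two hyperbolic cases the
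convexity of the table does not imply $k>0$, and this has to be proved.
Along an invariant circle, a star denotes the value of a function at the next
chord, that is, at $\tau(t)$.

\stm{Lemma 6.1}{Let $\alpha$ be a $4$-periodic circle of a symmetric table.
Then $T^2=\Rf_O$ and $C>0$ on $\alpha$. Moreover $k>0$, and there is a
constant $c>0$ such that
\begin{equation}\label{radon}
\gamma^*=c\,\gamma',\qquad \tau'=c^2k,\qquad kk^*=c^{-4},\qquad ss^*=c^2 .
\end{equation}}

\pf The circle $\tilde\alpha=\Rf_O\alpha$ is also $4$-periodic; let
$\tilde\tau$ be its circle map. If a point of $\alpha$ lay strictly above
$\tilde\alpha$, so would its whole orbit. The twist condition would then give
$\tau>\tilde\tau$ along that orbit, and so $\tau^4(t)>\tilde\tau^4(t)=t+L$,
which is false. Exchanging the two circles, we find $\tilde\alpha=\alpha$.
Hence $\tau$ commutes with the shift by $L/2$. The increasing map
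$\tau^2-L/2$ is then an involution, so it is the identity. This proves that
$T^2=\Rf_O$ on $\alpha$.

For consecutive points $X_0,X_1,X_2$ on $\alpha$ we now have
$\hat X_2=-\hat X_0$. Computing $\hat X_2\pm\hat X_1$ from \eqref{chord},
\[
C^*\gamma^*=S\gamma',\qquad S^*(\gamma')^*=-C\gamma .
\]
The function $c=[\gamma,\gamma^*]$ is positive, because $t<\tau(t)<t+L/2$.
We pair the first equation with $\gamma$ and the second with $\gamma^*$, and
get $cC^*=S$ and $S^*=cC$. So $C>0$, $ss^*=c^2$, $\gamma^*=c\gamma'$ and
$(\gamma')^*=-\gamma/c$.

Almost everywhere, $c'=[\gamma',\gamma^*]+\tau'[\gamma,(\gamma')^*]=0$. As
$c$ is Lipschitz, it is constant. The equation $\gamma\circ\tau=c\gamma'$ now
shows that $\tau$ is $C^1$, and its derivative gives $\tau'=c^2k$. Since
$\tau$ is increasing and $\tau^2$ is a shift, $k\ge0$ and $c^4kk^*=1$. \epf

The constant $c=\det(O,m,m^*)$ has a simple meaning. The triangle
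$X_0X_1X_2$ has midpoints $m$, $m^*$ and $O$. On $S^2$ and $H^2$, $c$ is
therefore the sine of half its area \cite[\S6]{RO}, and $c'=0$ is the
stationarity in the composition law for $T^2=\Rf_O$. The first equation in
\eqref{radon} says that $\gamma$ is a Radon curve. Such curves are well known
in the euclidean version of this problem; compare \cite{BBN}. Here they
arise in every geometry, as projections of the table.

\stm{Proposition 6.1}{A $4$-periodic circle $\alpha$ of a symmetric table
satisfies
\[
\HH(\alpha)=\frac\pi2\Big(\oint\sqrt k\,dt-2\pi\Big)\le0,
\]
and equality holds only if the table is a conic.}

\pf By \eqref{radon}, the substitution $t\mapsto\tau(t)$ preserves
$\sqrt k\,dt$ and replaces $s\sqrt k$ by its reciprocal. As
$\arctan u+\arctan(1/u)=\pi/2$, the first term of \eqref{H} equals
$\frac\pi2\oint\sqrt k\,dt$.

For the second term, let $\zeta=e^\ell=\hat X_1/\hat X_0$. Since
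$\hat X_2=-\hat X_0$, we have $\zeta^*=-1/\zeta$ and $\ell^*=i\pi-\ell$. By
\eqref{Ng}, $N\gamma'/(N\gamma')^*=(1-\zeta)/(1+\zeta)$. The same
substitution therefore gives
\[
2\oint\ell\,d\log(N\gamma')=i\pi\oint d\log(N\gamma')^*
+\oint\log\zeta\;d\log\frac{1-\zeta}{1+\zeta}.
\]
The curve $\gamma'$ winds once around $0$, so the first term on the right is
$-2\pi^2$. The last term vanishes by Cauchy's theorem, since $\zeta$ stays in
the upper half-plane. This proves the formula.

By \eqref{areas} and \eqref{BS},
$\oint\sqrt k\,dt\le2\sqrt{|K|\,|K^\circ|}\le2\pi$. In the case of equality
$\gamma$ is an ellipse $E(\gamma)=1$, with $E$ a quadratic form. Comparing
with $\kappa|\gamma|^2+\epsilon q^2=1$, we get
$E(\gamma/q)-\kappa|\gamma/q|^2=\epsilon$. So the oval $\gamma/q$ is an
ellipse. \epf

Together with Proposition 4.1 and Lemma 2.2, this proves:

\stm{Theorem 6.1}{Consider the outer billiard on $\R^2$, $S^2$ or $H^2$, or
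the ordinary billiard on $S^2$ or $H^2$, for a centrally symmetric convex
domain with $C^2$ boundary of positive curvature. If there is a $4$-periodic
circle whose inside is integrable, then the boundary is a conic. In
particular, this is so if the inside of some invariant circle of rotation
number greater than $1/4$ is integrable.}

In the euclidean plane we may use the other side of the circle instead,
assuming nothing near the table:

\stm{Theorem 6.2}{Let the outer billiard about a symmetric table in $\R^2$
have a $4$-periodic circle $\alpha$. Suppose that the outside of $\alpha$ is
integrable, and that every compact set is enclosed by an invariant circle.
Then the table is an ellipse.}

\pf Take invariant circles $\alpha_n$ on which $\min s\to\infty$. On them
$\arctan(s\sqrt k)\to\pi/2$ and $\ell\to i\pi$ uniformly, while $N=1$. So
\[
\HH(\alpha_n)\longrightarrow\pi\oint\sqrt k\,dt-2\pi^2=2\HH(\alpha).
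\]
Proposition 4.1 gives $\HH(\alpha_n)\ge\HH(\alpha)$. Hence
$\HH(\alpha)\ge0$, and Proposition 6.1 applies. \epf

\section{Conclusion}

Described by centers and chords, and projected along a base point, five
billiards lead to the same functional $\HH$. Integrability makes it
nonnegative. On a circle of symmetric quadrilaterals, or of euclidean
triangles seen from the Santal\'o point, it is negative unless the table is a
conic.

We have not proved the strongest form of the Birkhoff--Poritsky conjecture
for these billiards, in which the integrable region is an arbitrarily thin
neighborhood of the boundary. Nor have we removed the symmetry on curved
surfaces. Proposition 4.1 and the identity \eqref{A1}, with $N\gamma'$ in
place of $\gamma'$ and the areas of the projected triangles in place of the
$s_i$, do not depend on flatness. What is missing there is a substitute for
the relations \eqref{PQ}, \eqref{sdot} and the estimate \eqref{A2}. The
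ordinary euclidean billiard, treated in \cite{BM}, corresponds to the
degenerate value $\epsilon=0$ and is not covered here.

\section*{Appendix}

\noindent{\it The logarithmic term:} We prove \eqref{A1}. The main step is
the classical Steinberg relation for the form $\log f\,d\log(1-f)$, which
here reduces to Cauchy's theorem.

Let $\ell_i=\log(z_{i+1}/z_i)$ and $\sigma_i=\log s_i$, so that
$\sum\ell_i=2\pi\sqrt{-1}$. We have
$\gamma'(t_i)=z_i(e^{\ell_i}-1)/(2s_i)$. The integral of
$\ell_i\,d\log(e^{\ell_i}-1)$ vanishes, because $e^{\ell_i}$ stays in the
upper half-plane. So the left side of \eqref{A1} equals
\[
Z=\oint\sum_i\ell_i\,(d\log z_i-d\sigma_i).
\]

By Cramer's rule, the vectors $w_i=s_{i+1}z_i$ have sum zero. Put
\[
\mu_i=\log(w_{i+1}/w_i)=\ell_i+\sigma_{i+2}-\sigma_{i+1}.
\]
Since $w_3/w_1=-1-w_2/w_1$, all three $\mu_i$ are holomorphic functions of
the single variable $w_2/w_1$ in the upper half-plane. Their sum is
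$2\pi\sqrt{-1}$, and $w_1$ winds once around $0$. Hence
\begin{align*}
\oint\sum_i\mu_i\,d\log w_i
&=2\pi\sqrt{-1}\oint d\log w_1
+\oint\big\{(\mu_2+\mu_3)\,d\mu_1+\mu_3\,d\mu_2\big\}\\
&=-4\pi^2 .
\end{align*}
Substituting $d\log w_i=d\log z_i+d\sigma_{i+1}$, the integrand on the left
becomes
\[
\sum\ell_i\,d\log z_i+\sum\ell_i\,d\sigma_{i+1}-\sum\sigma_i\,d\ell_{i+1}
+\sum(\sigma_{i+2}-\sigma_{i+1})\,d\sigma_{i+1}.
\]
After an integration by parts, the two middle sums contribute
\[
\oint\sum\ell_i\,d(\sigma_{i+1}+\sigma_{i-1})=-\oint\sum\ell_i\,d\sigma_i,
\]
because $\sum\ell_i$ is constant. The last sum contributes
$\oint\sum\sigma_{i+1}\,d\sigma_i=-\int_0^L\eta\,dt$. Therefore
$-4\pi^2=Z-\int_0^L\eta\,dt$, which is \eqref{A1}.

\medskip
\noindent{\it The pointwise estimate:} We prove \eqref{A2} for all $s_i>0$
with sum $1$ and all $v_i\ge0$, taking \eqref{PQ}--\eqref{eta} as
definitions. For fixed $s_i$, the left side is linear in $v=(v_1,v_2,v_3)$.
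The right side is homogeneous and superadditive in $v$, being a multiple of
the geometric mean of two nonnegative linear functions. By cyclic symmetry it
is enough to take $v=(1,0,0)$. Then
\[
P=2s_1,\qquad Q=s_2^{-2}+s_3^{-2},\qquad
\dot s_1=0,\qquad \dot s_2=-\dot s_3=1-2s_1 .
\]
Write $\beta=s_1$. After multiplication by $2s_2s_3$, the claim reads
\[
(1-\beta)+(1-2\beta)\Big(s_2\log\frac\beta{s_2}+s_3\log\frac\beta{s_3}\Big)
\le\sqrt{6\beta(s_2^2+s_3^2)} .
\]
The right side is at least $(1-\beta)\sqrt{3\beta}$.

If $\beta\ge1/2$, both logarithms are positive, so the left side is at most
$1-\beta$ and the claim holds. If $\beta<1/2$, the concavity of the logarithm
gives
\[
s_2\log\frac\beta{s_2}+s_3\log\frac\beta{s_3}
\le(1-\beta)\log\frac{2\beta}{1-\beta}\le3\beta-1 .
\]
It remains to observe that, with $u=\sqrt{3\beta}$,
\[
(1-\beta)(u-1)-(1-2\beta)(3\beta-1)=\tfrac13\,u\,(u-1)^2(2u+3)\ge0 .
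\]
This proves \eqref{A2}.

\end{document}
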